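\documentclass[11pt]{amsart}

\usepackage{amssymb}
\usepackage[colorlinks=true, citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{nota}[equation]{Notation}
\newtheorem*{prob}{Problem}
\newtheorem*{Structure}{Structure of the Paper}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\CP}{\mathbb{C}P}
\newcommand{\HP}{\mathbb{H}P}
\newcommand{\OP}{\mathbb{O}P}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Scal}{\operatorname{Sc}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\avg}[1]{\langle #1 \rangle}
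\renewcommand{\phi}{\varphi}

\begin{document}

\title{Projective Spaces and the Laplace Spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the complex projective plane is determined up to isometry, among all closed Riemannian manifolds, by the spectrum of its Laplacian on functions. In every dimension, we show that this spectrum determines the complex, quaternionic and octonionic projective spaces within a class that contains all Einstein manifolds and all manifolds of special holonomy. We also show that $\CP^n$ and $\HP^n$ are determined among all closed Riemannian manifolds by their spectrum on $p$-forms, for an explicit set of degrees $p$ that contains more than sixty percent of all degrees when $n$ is large. As part of the proof, we express the first three heat invariants through symmetric polynomials in the eigenvalues of the Jacobi operator, and we establish a sharp inequality between these polynomials for metrics with periodic geodesic flow.
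\end{abstract}

\maketitle

\tableofcontents

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}\label{sec:introduction}

The simply-connected compact symmetric spaces of rank one are the round spheres and the projective spaces $\CP^n$, $\HP^n$ and $\OP^2$. Their spectra are known explicitly, which makes them basic test cases for the inverse spectral problem. Berger \cite{Berger} and Tanno \cite{Tanno} used the heat invariants to show that a round sphere of dimension at most six is determined by its spectrum. Their arguments rely on the vanishing of the Weyl tensor of the model, and so they do not apply to the remaining spaces.

Throughout, manifolds are closed and connected, and \emph{isospectral} refers to the Laplacian on functions unless a form degree is specified. By a \emph{projective space} we mean one of
$$X = \CP^n \ (n \geq 2), \qquad X = \HP^n \ (n\geq 2), \qquad X = \OP^2,$$
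with its symmetric metric, scaled so that the sectional curvatures fill $[1,4]$. We write $m = \dim X$, and we set $k = 1$, $3$ or $7$ in the three cases.

\begin{prob}
Is a Riemannian manifold that is isospectral to a projective space $X$ isometric to $X$?
\end{prob}

Earlier work on this question either restricts the competing metrics or uses the spectra on forms. Among K\"ahler manifolds, Tanno \cite{Tanno} characterized $\CP^n$ by its spectrum for $n \leq 6$. Chen and Vanhecke \cite{CV}, Li \cite{Li} and others studied the corresponding question for the spectrum on $p$-forms. Liu and Xu \cite{LX} recently completed this line of work by showing that the spectrum in any one degree determines $\CP^n$ among K\"ahler manifolds. Bettiol, Lauret and Piccione \cite{BLP} showed that the homogeneous metrics on compact rank one symmetric spaces are mutually distinguished by their spectra. Donnelly \cite{Donnelly} proved that the spectra in degrees $0$, $1$ and $2$ together detect whether a manifold is a locally symmetric Einstein space, and Perrone \cite{Perrone} gave a characterization of $\CP^2$ by its spectrum on one-forms. To our knowledge, the Problem itself has not been resolved for any $X$.

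Our approach resembles the work of Lin, Schmidt and Sutton \cite{LSS} on locally homogeneous elliptic three-manifolds. They write the heat invariants as symmetric polynomials in three Christoffel symbols and solve for the multiset of these symbols. When the equations leave an ambiguity, they remove it with an inequality expressing that the symbols are real. We treat metrics with no symmetry, using the eigenvalues of the Jacobi operator in place of the Christoffel symbols. The heat invariants now see only \emph{averages} of symmetric polynomials, and the role of the inequality is to turn these averages into pointwise information.

%%%%%%%%%%%%%%%%%%%%
\subsection{On hearing the complex projective plane}
Our first result settles the Problem in dimension four.

\begin{thm}[Spectral uniqueness of $\CP^2$]\label{thm:CP2}
A Riemannian manifold isospectral to $\CP^2$ is isometric to $\CP^2$.
\end{thm}

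\noindent
No assumption is made on the topology of the manifold, its orientability, or the existence of a complex structure.

%%%%%%%%%%%%%%%%%%%%
\subsection{On hearing the projective spaces of higher dimension}
Let $\Scal$ denote the scalar curvature, $\avg{\Scal}$ its mean value, and $E = \Ric - \frac{1}{m}\Scal\, g$ the trace-free Ricci tensor.

\begin{thm}[Spectral uniqueness among Einstein manifolds]\label{thm:Einstein}
Let $(M,g)$ be isospectral to a projective space $X$ of dimension $m$. Then
\begin{equation}\label{eq:Main}
\int_M |E|^2 \;\geq\; \Big(\frac{3}{2} - \frac{1}{m}\Big) \int_M \big(\Scal - \avg{\Scal}\big)^2,
\end{equation}
with equality if and only if $(M,g)$ is isometric to $X$. In particular, an Einstein manifold isospectral to $X$ is isometric to $X$.
\end{thm}

\begin{cor}\label{cor:Holonomy}
Let $(M,g)$ be isospectral to a projective space $X$. If the restricted holonomy group of $(M,g)$ is not $\SO(m)$, then $(M,g)$ is isometric to $X$.
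\end{cor}

\noindent
The corollary contains the function case of the theorem of Liu and Xu for $n \geq 2$, and it applies equally to $\HP^n$ and $\OP^2$. We do not settle the Problem for $m \geq 6$. What remains open there is the existence of an isospectral manifold for which \eqref{eq:Main} is strict.

%%%%%%%%%%%%%%%%%%%%
\subsection{Recovering a metric from a single spectrum on forms}
For many form degrees, no hypothesis on the competing metric is needed. Given $m \geq 4$ and $0 \leq p \leq m$, set
\begin{equation}\label{eq:uw}
u = \frac{p(m-p)}{m(m-1)}, \qquad w = \frac{p(p-1)(m-p)(m-p-1)}{m(m-1)(m-2)(m-3)},
\end{equation}
\begin{equation}\label{eq:abc}
\alpha = \frac{1}{270} - \frac{u}{18} + \frac{w}{3}, \qquad
\beta = -\frac{1}{108} + \frac{5u}{9} - \frac{7w}{3}, \qquad
\gamma = \frac{\beta}{m} + \frac{1}{72} - \frac{u}{6} + \frac{w}{2}.
\end{equation}
Let $\tau = 1-4u$ if $X = \CP^n$, and let $\tau = 1 - 8u + 16w$ if $X = \HP^n$. We call the degree $p$ \emph{admissible} for $X$ if
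$$u \neq \tfrac16, \qquad \tau \neq 0, \qquad \alpha > 0, \qquad \beta \geq 0, \qquad \gamma \geq 0.$$

\begin{thm}\label{thm:Forms}
Let $X$ be $\CP^n$ or $\HP^n$, with $n \geq 2$.
\begin{enumerate}
\item If $p$ is admissible, then every Riemannian manifold with the same spectrum on $p$-forms as $X$ is isometric to $X$.
\item If $m \geq 32$ and $\frac{m}{50} \leq \min(p, m-p) \leq \frac{m}{8}$, then $p$ is admissible.
\item If $m$ is sufficiently large, then more than sixty percent of the degrees $0 \leq p \leq m$ are admissible.
\end{enumerate}
\end{thm}

\noindent
In the admissible degrees, this removes the K\"ahler hypothesis from the theorem of Liu and Xu.

%%%%%%%%%%%%%%%%%%%%
\subsection{Recovering a metric from two symmetric polynomials}
The preceding results rest on a statement that does not involve the spectrum. Let $SM$ be the unit tangent bundle of an $m$-dimensional manifold, let $\phi_t$ be its geodesic flow, and let $\avg{\,\cdot\,}$ denote the mean with respect to Liouville measure. For $v \in SM$, the \emph{Jacobi operator} $R_v$ is the symmetric endomorphism of $v^\perp$ whose quadratic form at a unit vector $y$ is the sectional curvature of $v \wedge y$. Let $[\nu_1(v), \dots, \nu_{m-1}(v)]$ be the multiset of eigenvalues of $R_v - I$, and set
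$$T_1 = \nu_1 + \dots + \nu_{m-1}, \qquad T_2 = \nu_1^2 + \dots + \nu_{m-1}^2 .$$
On a projective space the multiset consists of $k$ threes and $m-1-k$ zeros, so $T_1 = 3k$ and $T_2 = 9k$.

\begin{thm}\label{thm:Inequalities}
Let $(M,g)$ have dimension $m \geq 2$, and suppose $\phi_\pi = \id$. Then all unit speed geodesics have the same number $j$ of conjugate points in $(0,\pi)$, counted with multiplicity, and
\begin{enumerate}
\item $j \leq \big(\frac{\pi^2}{12} - \frac{11}{16}\big) \avg{T_2}$;
\item $\avg{T_1} \leq \sqrt{j \avg{T_2}}$.
\end{enumerate}
If equality holds in $(2)$ and $\avg{T_1} > 0$, then $(M,g)$ is locally symmetric and, for every $v$, the multiset $[\nu_1(v), \dots, \nu_{m-1}(v)]$ consists of $j$ copies of $\avg{T_1}/j$ and $m-1-j$ zeros.
\end{thm}

\noindent
When $j = 0$, the second inequality is the classical bound of Berger and Green on the total scalar curvature \cite{Green}, and our proof uses their test fields. The first inequality is an application of the Birman--Schwinger principle (see \cite[Sec.~XIII.3]{RS}). It allows us to control $j$ without knowing that all prime closed geodesics have the same length.

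\begin{Structure}
In Section~\ref{sec:Heat} we express the first three heat invariants in terms of $T_1$ and $T_2$. Section~\ref{sec:Periodic} is devoted to Theorem~\ref{thm:Inequalities} and the characterization of the projective spaces that follows from it. In Section~\ref{sec:Period} we show that the condition $\phi_\pi = \id$ is audible in the cases we need. These ingredients are combined in Section~\ref{sec:Proofs} to prove the spectral results.
\end{Structure}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Heat invariants as symmetric polynomials in the Jacobi eigenvalues}\label{sec:Heat}

The goal of this section is Corollary~\ref{cor:HeatComparison}, which records what the first three heat invariants say about $\avg{T_1}$ and $\avg{T_2}$. We obtain it by averaging over the fibers of $SM$ and substituting into Patodi's formulae.

\begin{nota}
Functions on $M$ are regarded as functions on $SM$, so that $\avg{f}$ is the usual mean value of $f$ over $M$. The norm of a tensor is the square root of the sum of the squares of all its components in an orthonormal frame. We write
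$$e = \avg{|E|^2}, \qquad s = \big\langle (\Scal - \avg{\Scal})^2 \big\rangle .$$
Both quantities vanish on an Einstein manifold of dimension at least three.
\end{nota}

\begin{lem}\label{lem:FiberAverages}
On a Riemannian manifold of dimension $m$ we have
$$\avg{T_1} + m-1 = \frac{\avg{\Scal}}{m}, \qquad
\avg{T_2} + 2\avg{T_1} + m-1 = \frac{\avg{|\Ric|^2} + \frac32 \avg{|R|^2}}{m(m+2)} .$$
\end{lem}

\begin{proof}
The left-hand sides are $\avg{\tr R_v}$ and $\avg{\tr R_v^2}$. The first formula follows from $\tr R_v = \Ric(v,v)$. For the second, write $\tr R_v^2 = \sum R_{aijb}R_{ahlb}\,v_iv_jv_hv_l$. The mean of $v_iv_jv_hv_l$ over the unit sphere is
$$\frac{\delta_{ij}\delta_{hl} + \delta_{ih}\delta_{jl} + \delta_{il}\delta_{jh}}{m(m+2)}.$$
The three contractions are $|\Ric|^2$, $|R|^2$ and $\sum R_{aijb}R_{ajib}$. The last of these equals $\frac12|R|^2$ by the first Bianchi identity.
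\end{proof}

Let $\Delta_p$ be the Hodge Laplacian on $p$-forms. As $t \searrow 0$, we have
$$\Tr e^{-t\Delta_p} \sim (4\pi t)^{-m/2} \sum_{l \geq 0} a_l^p\, t^l,$$
so the spectrum of $\Delta_p$ determines $m$ and the heat invariants $a_l^p$. For $m \geq 4$ and with $u$, $w$ as in \eqref{eq:uw}, Patodi's formulae \cite{Patodi} read
$$a_0^p = \binom{m}{p} \vol(M), \qquad \frac{a_1^p}{a_0^p} = \Big(\frac16 - u\Big) \avg{\Scal},$$
\begin{equation}\label{eq:Patodi}
\begin{split}
\frac{a_2^p}{a_0^p} = {}& \Big(\frac{1}{180} - \frac{u}{12} + \frac{w}{2}\Big) \avg{|R|^2}
+ \Big(-\frac{1}{180} + \frac{u}{2} - 2w\Big) \avg{|\Ric|^2} \\
& + \Big(\frac{1}{72} - \frac{u}{6} + \frac{w}{2}\Big) \avg{\Scal^2}.
\end{split}
\end{equation}

\begin{prop}\label{prop:HeatSymmetric}
With $\alpha$, $\beta$ and $\gamma$ as in \eqref{eq:abc},
$$\frac{a_2^p}{a_0^p} = \alpha\, m(m+2)\big(\avg{T_2} + 2\avg{T_1} + m-1\big) + \gamma\, m^2\big(\avg{T_1} + m-1\big)^2 + \beta e + \gamma s .$$
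\end{prop}

\begin{proof}
Use Lemma~\ref{lem:FiberAverages} to eliminate $\avg{|R|^2}$ from \eqref{eq:Patodi}. The coefficient of $\avg{|R|^2}$ there is $\frac32\alpha$, and after the substitution the coefficient of $\avg{|\Ric|^2}$ is $\beta$. Now use $\avg{|\Ric|^2} = e + \frac1m \avg{\Scal^2}$ and $\avg{\Scal^2} = s + \avg{\Scal}^2$, together with the first formula of the lemma.
\end{proof}

\begin{cor}\label{cor:HeatComparison}
Suppose $(M,g)$ has the same spectrum on $p$-forms as a projective space $X$, and that $u \neq \frac16$. Then $\dim M = m$, $\vol(M) = \vol(X)$, $\avg{T_1} = 3k$, and
\begin{equation}\label{eq:Comparison}
\alpha\, m(m+2)\big(\avg{T_2} - 9k\big) + \beta e + \gamma s = 0 .
\end{equation}
For $p = 0$, this equation becomes
\begin{equation}\label{eq:ComparisonFunctions}
m(m+2)\big(\avg{T_2} - 9k\big) = \frac52 \Big( e - \Big(\frac32 - \frac1m\Big) s \Big).
\end{equation}
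\end{cor}

\begin{proof}
The invariants $a_0^p$ and $a_1^p$ determine the volume and $\avg{\Scal}$, and hence $\avg{T_1}$. On $X$ we have $T_2 = 9k$ and $e = s = 0$, so \eqref{eq:Comparison} follows from Proposition~\ref{prop:HeatSymmetric}. When $p = 0$ we have $\alpha = \frac{1}{270}$, $\beta = -\frac{1}{108}$ and $\gamma = \frac{1}{72} - \frac{1}{108m}$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Recovering the Jacobi eigenvalues from their symmetric polynomials}\label{sec:Periodic}

In this section we prove Theorem~\ref{thm:Inequalities}, and we assume throughout that $\phi_\pi = \id$. Along each geodesic we compare the index form on $[0,\pi]$ with that of the unit sphere. We then average over $SM$, using the invariance of Liouville measure under the flow.

%%%%%%%%%%%%%%%%%%%%
\subsection{The index form}
Fix $v \in SM$, and identify the normal spaces along the geodesic with initial velocity $v$ with $\R^{m-1}$ by means of a parallel orthonormal frame. Let $V(t)$ be the symmetric matrix that represents $R_{\phi_t v} - I$. Then
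\begin{equation}\label{eq:TracesAlongFlow}
\tr V(t) = T_1(\phi_t v), \qquad |V(t)|^2 = T_2(\phi_t v).
\end{equation}
On $L^2([0,\pi], \R^{m-1})$, with Dirichlet boundary conditions, consider
$$H_0 = -\frac{d^2}{dt^2} - 1, \qquad H = H_0 - V .$$
The quadratic form of $H$ is the index form of the geodesic. The operator $H_0$ has eigenvalues $l^2-1$, for $l \geq 1$, with eigenfunctions $\sin(lt)\,y$, where $y \in \R^{m-1}$.

\begin{lem}\label{lem:Index}
\leavevmode
\begin{enumerate}
\item The kernel of $H$ has dimension $m-1$. The number $j$ of negative eigenvalues of $H$ equals the number of conjugate points in $(0,\pi)$ and does not depend on $v$.
\item If $l \geq 0$ is an integer, then a geodesic segment with length in $(l\pi, (l+1)\pi)$, in $M$ or in its universal cover $\widetilde M$, has index between $l(j+m-1)$ and $l(j+m-1) + j$.
\item The universal cover $\widetilde M$ is compact.
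\end{enumerate}
\end{lem}

\begin{proof}
Since $d\phi_\pi = \id$, every normal Jacobi field is $\pi$-periodic. In particular, every such field that vanishes at $0$ also vanishes at $\pi$, so $\dim \ker H = m-1$. The Morse index theorem identifies $j$ with the number of conjugate points in $(0,\pi)$. The eigenvalues of $H$ depend continuously on $v$ and the nullity is constant. Hence $j$ is constant on the connected manifold $SM$.

By periodicity, each interval $(l\pi, (l+1)\pi)$ contains $j$ conjugate points, and each positive multiple of $\pi$ is conjugate with multiplicity $m-1$. This gives $(2)$. It also shows that no geodesic of $\widetilde M$ minimizes beyond length $\pi$, which gives $(3)$.
\end{proof}

\begin{lem}\label{lem:RealRoots}
Let $A$ be a real symmetric matrix with at most $j$ positive eigenvalues. Then $\tr A \leq \sqrt{j}\,|A|$. If equality holds and $\tr A > 0$, then $A$ has one positive eigenvalue of multiplicity $j$, and its other eigenvalues are zero.
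\end{lem}

\begin{proof}
The trace is at most the sum of the positive eigenvalues. Apply the Cauchy--Schwarz inequality to this sum, and inspect the equality case in both steps.
\end{proof}

%%%%%%%%%%%%%%%%%%%%
\subsection{The proof of Theorem~\ref{thm:Inequalities}}

\begin{proof}[Proof of Theorem~\ref{thm:Inequalities}]
The constancy of $j$ is contained in Lemma~\ref{lem:Index}.

$(1)$ Let $G$ be the operator that vanishes on $\ker H_0$ and inverts $H_0$ on $(\ker H_0)^\perp$. It is non-negative and of trace class, with the continuous scalar kernel
$$G(t,t') = \frac{2}{\pi} \sum_{l \geq 2} \frac{\sin(lt)\sin(lt')}{l^2-1}.$$
This kernel satisfies
$$\int_0^\pi\!\!\int_0^\pi G(t,t')^2 \,dt\,dt' = \sum_{l \geq 2} \frac{1}{(l^2-1)^2} = \frac{\pi^2}{12} - \frac{11}{16}.$$

The eigenfunctions of $H$ with non-positive eigenvalue span a space of dimension $j+m-1$. Since $\dim \ker H_0 = m-1$, this space meets $(\ker H_0)^\perp$ in a subspace $F$ of dimension at least $j$. Put $K = G^{1/2} V G^{1/2}$. For $Y \in F$ and $Z = H_0^{1/2} Y$ we have $G^{1/2} Z = Y$, and therefore
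$$(KZ, Z) = (VY, Y) \geq (H_0 Y, Y) = \|Z\|^2 .$$
The map $Y \mapsto Z$ is injective on $F$. By the min-max principle, the compact self-adjoint operator $K$ has at least $j$ eigenvalues greater than or equal to one. Consequently,
\begin{align*}
j \leq \Tr K^2 &= \int_0^\pi\!\!\int_0^\pi G(t,t')^2 \tr\big(V(t)V(t')\big) \,dt\,dt' \\
&\leq \int_0^\pi\!\!\int_0^\pi G(t,t')^2\, \frac{T_2(\phi_t v) + T_2(\phi_{t'} v)}{2} \,dt\,dt' .
\end{align*}
Averaging over $v \in SM$ gives $(1)$.

$(2)$ Define the symmetric matrix
$$A(v) = \frac{2}{\pi} \int_0^\pi \sin^2(t)\, V(t)\,dt .$$
Its trace and norm do not depend on the choice of frame, and they are continuous functions on $SM$. For $Y(t) = \sin(t)\,y$ we have
$$(HY, Y) = -\frac{\pi}{2}\, y^{\mathsf T} A(v)\, y .$$
Since $H$ has exactly $j$ negative eigenvalues, $A(v)$ has at most $j$ positive eigenvalues. Lemma~\ref{lem:RealRoots} then yields
\begin{equation}\label{eq:Step1}
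\tr A(v) \leq \sqrt{j}\,|A(v)| .
\end{equation}
As $\frac{2}{\pi}\sin^2(t)\,dt$ is a probability measure on $[0,\pi]$, we also have
\begin{equation}\label{eq:Step2}
|A(v)|^2 \leq \frac{2}{\pi} \int_0^\pi \sin^2(t)\, |V(t)|^2\,dt ,
\end{equation}
with equality if and only if $V(t)$ is constant. Averaging over $SM$ and using \eqref{eq:TracesAlongFlow}, we find
\begin{equation}\label{eq:Chain}
\avg{T_1} = \avg{\tr A} \leq \sqrt{j}\,\avg{|A|} \leq \sqrt{j \avg{|A|^2}} \leq \sqrt{j \avg{T_2}} .
\end{equation}

Finally, suppose that $\avg{T_1} > 0$ and that equality holds in $(2)$. Then $j \geq 1$, and each inequality in \eqref{eq:Chain} is an equality. By continuity, \eqref{eq:Step1} and \eqref{eq:Step2} are equalities for every $v$, and $|A|$ is constant. Hence $V(t) = A(v)$ for all $t \in [0,\pi]$, and $\tr A(v) = \avg{T_1}$. Lemma~\ref{lem:RealRoots} shows that $V(0) = R_v - I$ has the asserted eigenvalues. The equation $V'(0) = 0$ says that $(\nabla_v R)(\cdot, v)v = 0$ for every $v$, and this is equivalent to $\nabla R = 0$ \cite[2.35]{Besse}.
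\end{proof}

We will use the numerical bound $\frac{\pi^2}{12} - \frac{11}{16} < 0.135$.

\begin{cor}\label{cor:Rigidity}
Let $X$ be a projective space, and let $(M,g)$ have the same dimension and volume as $X$. Suppose that
$$\phi_\pi = \id, \qquad \avg{T_1} = 3k, \qquad \avg{T_2} \leq 9k .$$
When $X = \OP^2$, suppose in addition that $j$ is odd. Then $(M,g)$ is isometric to $X$.
\end{cor}

\begin{proof}
Theorem~\ref{thm:Inequalities}(1) gives $j < 1.215\,k$. For $k = 1$ and $k = 3$ this means $j \leq k$. For $k = 7$ it means $j \leq 8$, and so $j \leq 7$ by parity. Theorem~\ref{thm:Inequalities}(2) now gives
$$9k^2 \leq j \avg{T_2} \leq 9kj \leq 9k^2 .$$
Thus $j = k$ and equality holds. It follows that $(M,g)$ is locally symmetric, and that every $R_v$ has the eigenvalue $4$ with multiplicity $k$ and the eigenvalue $1$ with multiplicity $m-1-k$. The universal cover is then a symmetric space of positive sectional curvature, and these multiplicities identify it with $X$. Since the volumes agree, the covering $X \to M$ is an isometry.
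\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{On hearing the period of the geodesic flow}\label{sec:Period}

We now verify the dynamical hypotheses of Corollary~\ref{cor:Rigidity}. For functions, the argument goes back to Duistermaat and Guillemin \cite{DG}. Periodicity of the geodesic flow is also the first step in the work of Liu and Xu \cite{LX}. For forms, the spectrum at first yields only the period $2\pi$, and we include the argument that halves it.

Fix a degree $p$ and let $U(t) = \exp(it\sqrt{\Delta_p})$. Let $\Psi^0$ be the algebra of classical pseudodifferential operators of order zero on complex $p$-forms. We regard principal symbols as sections over $SM$, and we recall that an element of $\Psi^0$ is compact exactly when its principal symbol vanishes. For a bounded operator $B$, set
$$\omega_t(B) = \frac{\Tr(B e^{-t\Delta_p})}{\Tr e^{-t\Delta_p}} .$$
We use three standard facts. The sign conventions in them play no role below.

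\begin{enumerate}
\item[(F1)] (Egorov's theorem; see \cite{JS}.) If $B \in \Psi^0$, then $U(t)BU(-t) \in \Psi^0$. Its principal symbol is obtained from that of $B$ by parallel transport along the geodesic flow for time $t$. In particular, a scalar symbol $b$ is carried to $b \circ \phi_t$.
\item[(F2)] (See \cite[Secs.~1 and 3]{DG}, \cite{Duistermaat} and \cite[Chp.~VIII]{Taylor}.) The operator $U(t)$ is a Fourier integral operator associated to $\phi_t$. Thus $U(T) \in \Psi^0$ whenever $\phi_T = \id$. In that case, for $p = 0$, its principal symbol is the constant $i^{\pm\sigma}$, where the Maslov index $\sigma$ is the number of conjugate points in $(0,T]$, counted with multiplicity.
\item[(F3)] (The local Weyl law.) As $t \searrow 0$, we have $\omega_t(B) \to 0$ if $B$ is compact, and $\omega_t(B) \to \binom{m}{p}^{-1} \avg{\tr b}$ if $B \in \Psi^0$ has principal symbol $b$.
\end{enumerate}

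\begin{lem}\label{lem:Periodicity}
If $e^{iT\sqrt{\lambda}}$ converges as $\lambda \to \infty$ through the spectrum of $\Delta_p$, then $\phi_T = \id$.
\end{lem}

\begin{proof}
The hypothesis says that $U(T)$ is a constant of modulus one plus a compact operator. Hence $U(T)BU(-T) - B$ is compact for all $B \in \Psi^0$. By (F1), we have $b \circ \phi_T = b$ for every smooth function $b$ on $SM$.
\end{proof}

\begin{prop}\label{prop:PeriodFunctions}
If $(M,g)$ is isospectral to a projective space, then $\phi_\pi = \id$ and $j$ is odd.
\end{prop}

\begin{proof}
The distinct eigenvalues of $X$ are $\lambda_l = 4l(l+c)$, for $l \geq 0$, where $c = \frac12(m+k-1)$ is an integer. Since $\sqrt{\lambda_l} = 2l + c + O(1/l)$, we have $e^{i\pi\sqrt{\lambda_l}} \to (-1)^c$. Lemma~\ref{lem:Periodicity} gives $\phi_\pi = \id$, and the principal symbol of $U(\pi)$ is $(-1)^c$. By (F2), the integer $\sigma = j+m-1$ is even. As $m$ is even, $j$ is odd.
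\end{proof}

\begin{prop}\label{prop:PeriodForms}
Let $X$ be $\CP^n$ or $\HP^n$, and let $p$ be a degree with $\tau \neq 0$. If $(M,g)$ has the same spectrum on $p$-forms as $X$, then $\phi_\pi = \id$ on $SM$.
\end{prop}

\begin{proof}
We first work on $X$, where $\phi_\pi = \id$. Let $P_v$ be parallel transport around the closed geodesic of length $\pi$ with initial velocity $v$. If $W$ is a parallel field in the eigenspace of the Jacobi operator for the eigenvalue $4$ (respectively, $1$), then $\sin(2t)W$ (respectively, $\sin(t)W$) is a Jacobi field, and so it is $\pi$-periodic. Hence $P_v$ is the identity on a subspace of dimension $k+1$ and minus the identity on its orthogonal complement. It follows that $(-1)^p \tr \Lambda^p P_v$ is the coefficient of $y^p$ in $(1-y)^{k+1}(1+y)^{m-k-1}$. Writing $(1-y)^2 = (1+y)^2 - 4y$, we find that this coefficient is $\binom{m}{p}\tau$.

By (F2), we have $U(\pi) \in \Psi^0$. By (F1), conjugation by its principal symbol agrees with conjugation by $\Lambda^p P_v$. The symbol is therefore $\zeta(v) \Lambda^p P_v$ for a scalar $\zeta(v)$ of modulus one. The isometry group of $X$ commutes with $U(\pi)$ and is transitive on $SX$, so $\zeta$ is constant. Using $P_v^2 = I$ and (F3), we conclude that
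\begin{equation}\label{eq:TwoProperties}
U(2\pi) - \zeta^2 \text{ is compact}, \qquad \lim_{t \searrow 0} \omega_t(U(\pi)) = (-1)^p \zeta \tau \neq 0 .
\end{equation}
Both statements depend only on the spectrum of $\Delta_p$, so they also hold on $M$.

From now on we work on $M$, and we write $U = U(\pi)$. By Lemma~\ref{lem:Periodicity}, $\phi_\pi$ is a measure-preserving involution of $SM$. Suppose it is not the identity. The components of its fixed point set are then closed submanifolds of positive codimension, so this set has measure zero. We may therefore choose a measurable function with values $\pm 1$ that is odd under $\phi_\pi$ almost everywhere. Fix $\varepsilon > 0$. After smoothing this function and taking its odd part, we obtain a smooth function $b \colon SM \to [-1,1]$ with
$$b \circ \phi_\pi = -b, \qquad \avg{(1-b^2)^2} < \varepsilon^2 .$$
Let $B \in \Psi^0$ be self-adjoint with scalar principal symbol $b$. By (F1), the operator $UB + BU$ is compact, and so
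\begin{equation}\label{eq:Anticommute}
\omega_t(BUB) + \omega_t(B^2U) \to 0 .
\end{equation}

We claim that the difference of these two terms also tends to zero. Let $(B_{qr})$ be the matrix of $B$ in an orthonormal eigenbasis of $\Delta_p$, with eigenvalues $\mu_q^2$, where $\mu_q \geq 0$. Then
$$\big|\Tr\big((BUB - B^2U)e^{-t\Delta_p}\big)\big| \leq \sum_{q,r} |B_{qr}|^2\, \big|e^{-t\mu_q^2} - e^{-t\mu_r^2}\big| .$$
The mean value theorem gives
$$\big|e^{-t\mu_q^2} - e^{-t\mu_r^2}\big| \leq 2\sqrt{t}\,|\mu_q - \mu_r|\,\big(e^{-t\mu_q^2/2} + e^{-t\mu_r^2/2}\big).$$
The commutator $C = [\sqrt{\Delta_p}, B]$ is bounded, because $\sqrt{\Delta_p}$ has scalar principal symbol. By the Cauchy--Schwarz inequality, $\sum_r |B_{qr}|^2 |\mu_q - \mu_r| \leq \|B\|\,\|C\|$ for each $q$. The double sum is therefore at most
$$4\sqrt{t}\,\|B\|\,\|C\| \Tr e^{-t\Delta_p/2} = O(\sqrt{t}\,) \Tr e^{-t\Delta_p},$$
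which proves the claim.

Together with \eqref{eq:Anticommute}, the claim shows that $\omega_t(B^2U) \to 0$. On the other hand, the Cauchy--Schwarz inequality for the state $\omega_t$, combined with (F3), gives
$$\big|\omega_t\big((1-B^2)U\big)\big|^2 \leq \omega_t\big((1-B^2)^2\big) \to \avg{(1-b^2)^2} < \varepsilon^2 .$$
Thus $\limsup |\omega_t(U)| \leq \varepsilon$ for every $\varepsilon > 0$, which contradicts \eqref{eq:TwoProperties}.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{On hearing the geometry of a projective space}\label{sec:Proofs}

In view of the previous sections, each of the spectral theorems reduces to the inequality $\avg{T_2} \leq 9k$. For Theorems~\ref{thm:Einstein} and \ref{thm:Forms} it can be read off from Corollary~\ref{cor:HeatComparison}. For Theorem~\ref{thm:CP2} we first obtain a weaker bound on $\avg{T_2}$. This bound determines $j$, the value of $j$ determines the Euler characteristic, and the Euler characteristic forces the metric to be Einstein.

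%%%%%%%%%%%%%%%%%%%%
\subsection{The proof of Theorem~\ref{thm:Einstein} and Corollary~\ref{cor:Holonomy}}

\begin{proof}[Proof of Theorem~\ref{thm:Einstein}]
Suppose that $e \leq (\frac32 - \frac1m)s$. By Corollary~\ref{cor:HeatComparison}, $M$ has the dimension and volume of $X$, and it satisfies $\avg{T_1} = 3k$ and $\avg{T_2} \leq 9k$. Proposition~\ref{prop:PeriodFunctions} supplies the remaining hypotheses of Corollary~\ref{cor:Rigidity}, so $(M,g)$ is isometric to $X$. Therefore, \eqref{eq:Main} holds strictly unless $(M,g)$ is isometric to $X$. Both sides vanish on $X$, and indeed on any Einstein manifold.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:Holonomy}]
By Proposition~\ref{prop:PeriodFunctions} and Lemma~\ref{lem:Index}, we have $\phi_\pi = \id$ and $\widetilde M$ is compact. Moreover, $\widetilde M$ is not a Riemannian product. Otherwise, along a geodesic in one factor there would be a non-zero Jacobi field $tW$, with $W$ parallel and tangent to the other factor, and this field does not vanish at $t = \pi$.

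By the de Rham theorem and Berger's classification of holonomy groups \cite[Chps.~10 and 14]{BesseEinstein}, $\widetilde M$ is symmetric, quaternion-K\"ahler, Ricci-flat or K\"ahler. In the first three cases it is Einstein, and Theorem~\ref{thm:Einstein} applies.

Suppose $\widetilde M$ is K\"ahler, with K\"ahler form $\omega$ and Ricci form $\rho$. If all geodesics of a manifold are closed, then its universal cover has the integral cohomology ring of a compact rank one symmetric space \cite[Sec.~1.6]{FLS}. Hence $b_2(\widetilde M) = 1$, and $\rho$ is cohomologous to $\frac1m \avg{\Scal}\,\omega$. Integrating the pointwise identity
$$\rho \wedge \rho \wedge \omega^{m/2-2} = \frac{\Scal^2 - 2|\Ric|^2}{m(m-2)}\,\omega^{m/2}$$
gives $\avg{\Scal^2 - 2|\Ric|^2} = (1 - \frac2m)\avg{\Scal}^2$. This says that $e = (\frac12 - \frac1m)s$. The means $e$ and $s$ are the same on $M$ and $\widetilde M$, so \eqref{eq:Main} is not strict, and Theorem~\ref{thm:Einstein} applies again.
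\end{proof}

%%%%%%%%%%%%%%%%%%%%
\subsection{The proof of Theorem~\ref{thm:CP2}}

\begin{lem}\label{lem:Topology}
Let $(M,g)$ be a four-manifold with $\phi_\pi = \id$ and $j = 1$. Then $M$ is simply-connected and $\chi(M) = 3$.
\end{lem}

\begin{proof}
Choose two points of $\widetilde M$ that are not conjugate along any geodesic. By Lemma~\ref{lem:Index}(2), every geodesic joining them has index congruent to $0$ or $1$ modulo $4$. The fundamental theorem of Morse theory \cite[Thm.~17.3]{Milnor} shows that the loop space $\Omega\widetilde M$ is homotopy equivalent to a CW complex with no cells of dimension two or three. Hence
$$H_2(\Omega\widetilde M; \Q) = H_3(\Omega\widetilde M; \Q) = 0 .$$
The rational Hurewicz map of a connected loop space is injective \cite[Appendix]{MM}, and so
$$\pi_3(\widetilde M) \otimes \Q = \pi_4(\widetilde M) \otimes \Q = 0 .$$

Now $\widetilde M$ is a closed simply-connected four-manifold, so $H_2(\widetilde M) \cong \Z^b$ for some $b$, and $H_3(\widetilde M) = 0$. If $b = 0$, the Hurewicz theorem gives $\pi_4(\widetilde M) \cong \Z$, which is impossible. In Whitehead's exact sequence \cite{Whitehead}
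$$H_4(\widetilde M) \to \Gamma(\Z^b) \to \pi_3(\widetilde M),$$
the first group has rank one and the second has rank $\frac12 b(b+1)$. Since the third has rank zero, we obtain $b \leq 1$. Therefore $b = 1$ and $\chi(\widetilde M) = 3$.

A deck transformation acts on $H^2(\widetilde M; \Z) \cong \Z$ by $\pm 1$. By Poincar\'e duality, the square of a generator of this group generates $H^4(\widetilde M; \Z)$, so the action on $H^4$ is trivial. The Lefschetz number is thus $2 \pm 1 \neq 0$. Every deck transformation therefore has a fixed point, and we conclude that $M = \widetilde M$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:CP2}]
Let $(M,g)$ be isospectral to $\CP^2$. By Corollary~\ref{cor:HeatComparison} and Proposition~\ref{prop:PeriodFunctions}, $M$ is a four-manifold of volume $\frac{\pi^2}{2}$ with $\avg{T_1} = 3$ and $\phi_\pi = \id$.

As in \cite{BGM}, we combine \eqref{eq:Patodi} with the Chern--Gauss--Bonnet formula
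$$32\pi^2\chi(M) = \int_M \big(|R|^2 - 4|\Ric|^2 + \Scal^2\big)$$
to obtain
$$360\,a_2^0 = 64\pi^2\chi(M) + \int_M \Big(6|E|^2 + \frac92 \Scal^2\Big).$$
Comparing with $\CP^2$, which is Einstein and has Euler characteristic three, we find
\begin{equation}\label{eq:Euler}
6e + \frac92\, s = 128\,\big(3 - \chi(M)\big).
\end{equation}

By Lemma~\ref{lem:Index}(3), $\widetilde M$ is closed, so $\chi(\widetilde M) = 2 + b_2(\widetilde M) > 0$. Hence $\chi(M) \geq 1$, and \eqref{eq:Euler} gives $e \leq \frac{128}{3}$. Equation~\eqref{eq:ComparisonFunctions}, with $m = 4$ and $k = 1$, now yields
$$\avg{T_2} \leq 9 + \frac{5}{48}\, e \leq \frac{121}{9} < 14 .$$
By Theorem~\ref{thm:Inequalities}(1), we have $j < 0.135 \cdot 14 < 2$. Since $\avg{T_1} > 0$, Theorem~\ref{thm:Inequalities}(2) rules out $j = 0$. Thus $j = 1$, and Lemma~\ref{lem:Topology} gives $\chi(M) = 3$. Returning to \eqref{eq:Euler}, we see that $e = 0$. So $(M,g)$ is Einstein, and Theorem~\ref{thm:Einstein} shows that it is isometric to $\CP^2$.
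\end{proof}

%%%%%%%%%%%%%%%%%%%%
\subsection{The proof of Theorem~\ref{thm:Forms}}

\begin{proof}[Proof of Theorem~\ref{thm:Forms}]
$(1)$ Let $p$ be admissible, and let $(M,g)$ have the same spectrum on $p$-forms as $X$. Since $u \neq \frac16$, Corollary~\ref{cor:HeatComparison} applies. As $\alpha > 0$ and $\beta, \gamma \geq 0$, Equation~\eqref{eq:Comparison} gives $\avg{T_2} \leq 9k$. Proposition~\ref{prop:PeriodForms} gives $\phi_\pi = \id$, and the conclusion follows from Corollary~\ref{cor:Rigidity}.

For the remaining statements, put $\delta = u^2 - w$. The identity $(p-1)(m-p-1) = (m-1)(mu-1)$ shows that
$$\delta = \frac{u\,\big(m-1 - (4m-6)u\big)}{(m-2)(m-3)} .$$
For $0 \leq u \leq \frac14$, it follows that
\begin{equation}\label{eq:Delta}
0 \leq \delta \leq \frac{(m-1)^2}{8(2m-3)(m-2)(m-3)} .
\end{equation}
The right-hand side decreases to zero as $m$ grows, and it is less than $\frac{1}{400}$ when $m = 32$. In terms of $u$ and $\delta$,
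\begin{gather*}
3\alpha = \Big(u - \frac{1}{12}\Big)^2 + \frac{1}{240} - \delta, \qquad
\beta = \frac{-1 + 60u - 252u^2}{108} + \frac{7\delta}{3}, \\
\gamma = \frac{\beta}{m} + \frac12\Big(\Big(\frac16 - u\Big)^2 - \delta\Big),
\end{gather*}
and $\tau$ equals $1-4u$ or $(1-4u)^2 - 16\delta$. The quadratic polynomial in $\beta$ is positive between its roots
$$u_- = \frac{5 - 3\sqrt2}{42} = 0.0180\ldots, \qquad u_+ = \frac{5 + 3\sqrt2}{42} = 0.2200\ldots .$$

$(2)$ The hypotheses imply $0.0196 \leq u \leq \frac{7}{62}$ and $0 \leq \delta < \frac{1}{400}$. Hence $\alpha > 0$ and $\beta > 0$. Since $\frac16 - u > \frac{1}{20}$, we have $u \neq \frac16$ and $\gamma > 0$. Finally, $1 - 4u > \frac12$, so $\tau > 0$.

$(3)$ Put $x = p/m$, so that $u = \frac{m}{m-1}\,x(1-x)$. Consider the open set
$$\mathcal{U} = \Big\{ x \in (0,1) : u_- < x(1-x) < u_+, \ x(1-x) \neq \tfrac16 \Big\}.$$
By \eqref{eq:Delta} and the formulae above, for each compact subset of $\mathcal U$ and all sufficiently large $m$, every degree $p$ with $p/m$ in that subset is admissible. The set $\mathcal U$ is a finite union of intervals of total length $\sqrt{1-4u_-} - \sqrt{1-4u_+} > 0.61$, and the statement follows.
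\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\begin{thebibliography}{BGM}

\bibitem[Ber]{Berger} M. Berger, \emph{Le spectre des vari\'et\'es riemanniennes}, Rev. Roumaine Math. Pures Appl. \textbf{13} (1968), 915--931.

\bibitem[BGM]{BGM} M. Berger, P. Gauduchon and E. Mazet, \emph{Le spectre d'une vari\'et\'e riemannienne}, Lecture Notes in Math. 194, Springer, 1971.

\bibitem[Be1]{Besse} A. L. Besse, \emph{Manifolds all of whose geodesics are closed}, Springer, 1978.

\bibitem[Be2]{BesseEinstein} A. L. Besse, \emph{Einstein manifolds}, Springer, 1987.

\bibitem[BLP]{BLP} R. G. Bettiol, E. A. Lauret and P. Piccione, \emph{The first eigenvalue of a homogeneous CROSS}, J. Geom. Anal. \textbf{32} (2022).

\bibitem[CV]{CV} B.-Y. Chen and L. Vanhecke, \emph{The spectrum of the Laplacian of K\"ahler manifolds}, Proc. Amer. Math. Soc. \textbf{79} (1980), 82--86.

\bibitem[Do]{Donnelly} H. Donnelly, \emph{Symmetric Einstein spaces and spectral geometry}, Indiana Univ. Math. J. \textbf{24} (1974/75), 603--606.

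\bibitem[Du]{Duistermaat} J. J. Duistermaat, \emph{On the Morse index in variational calculus}, Adv. Math. \textbf{21} (1976), 173--195.

\bibitem[DG]{DG} J. J. Duistermaat and V. W. Guillemin, \emph{The spectrum of positive elliptic operators and periodic bicharacteristics}, Invent. Math. \textbf{29} (1975), 39--79.

\bibitem[FLS]{FLS} U. Frauenfelder, C. Labrousse and F. Schlenk, \emph{Slow volume growth for Reeb flows on spherizations and contact Bott--Samelson theorems}, J. Topol. Anal. \textbf{7} (2015), 407--451; arXiv:1307.7290.

\bibitem[Gr]{Green} L. W. Green, \emph{Auf Wiedersehensfl\"achen}, Ann. of Math. (2) \textbf{78} (1963), 289--299.

\bibitem[JS]{JS} D. Jakobson and A. Strohmaier, \emph{High energy limits of Laplace-type and Dirac-type eigenfunctions and frame flows}, Comm. Math. Phys. \textbf{270} (2007), 813--833.

\bibitem[Li]{Li} P. Li, \emph{Spectral rigidity of complex projective spaces, revisited}, arXiv:1608.02737.

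\bibitem[LSS]{LSS} S. Lin, B. Schmidt and C. Sutton, \emph{Geometric structures and the Laplace spectrum, Part II}, arXiv:1910.14118.

\bibitem[LX]{LX} K. Liu and H. Xu, \emph{A proof of the spectral rigidity for complex projective space}, arXiv:2611.03536.

\bibitem[Mi]{Milnor} J. Milnor, \emph{Morse theory}, Ann. of Math. Studies 51, Princeton University Press, 1963.

\bibitem[MM]{MM} J. Milnor and J. Moore, \emph{On the structure of Hopf algebras}, Ann. of Math. (2) \textbf{81} (1965), 211--264.

\bibitem[Pa]{Patodi} V. K. Patodi, \emph{Curvature and the fundamental solution of the heat operator}, J. Indian Math. Soc. \textbf{34} (1970), 269--285.

\bibitem[Pe]{Perrone} D. Perrone, \emph{On the spectral rigidity of $\mathbf{C}P^n$}, Proc. Amer. Math. Soc. \textbf{104} (1988), 871--875.

\bibitem[RS]{RS} M. Reed and B. Simon, \emph{Methods of modern mathematical physics IV: Analysis of operators}, Academic Press, 1978.

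\bibitem[Tan]{Tanno} S. Tanno, \emph{Eigenvalues of the Laplacian of Riemannian manifolds}, T\^ohoku Math. J. (2) \textbf{25} (1973), 391--403.

\bibitem[Tay]{Taylor} M. E. Taylor, \emph{Pseudodifferential operators}, Princeton University Press, 1981.

\bibitem[Wh]{Whitehead} J. H. C. Whitehead, \emph{A certain exact sequence}, Ann. of Math. (2) \textbf{52} (1950), 51--110.

\end{thebibliography}

\end{document}
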